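\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dTV}{d_{\mathrm{TV}}}

\title{Dimension Reduction by Identifying Coordinates\\ and the Sample Complexity of Non-Interactive Simulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reduce the dimension of a pair of correlated functions by identifying their coordinates with one another. This bounds the number $n_0$ of samples that two non-communicating players need to come $\eps$-close to any distribution on $[k]\times[k]$ that they could simulate with unlimited samples.
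\begin{enumerate}[(I)]
\item {\bf Arbitrary finite sources.} For every source $\mu$ we prove $n_0=O_\mu(\log^2k/\eps^2)$. Ghazi, Kamath \& Raghavendra gave a bound exponential in $k$ and $1/\eps$. Wang recently improved it to $(k/\eps)^{O_\mu(1)}$, with an exponent that depends on the source.
\item {\bf Transitive sources.} If the symmetries of $\mu$ act transitively on each player's alphabet, then $n_0=O_\mu(k^5/\eps)$. This class contains the doubly symmetric binary sources, so the dependence on $\eps$ matches Wang's $\Omega(1/\eps)$ lower bound.
\item {\bf Gaussian space.} The random projection of Ghazi et al.\ works in dimension $O(\log^2k/\eps^2)$ for arbitrary strategies, whatever the correlation. For polynomials of degree $d$, their dimension bound improves from $d^{O(d)}$ to $O(d^2)$.
\end{enumerate}
Whether the rate $1/\eps$ holds for every finite source remains open.
\end{abstract}

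\section{Introduction}

\subsection{Non-Interactive Simulation of Joint Distributions}

Correlated randomness is a basic resource in information theory, cryptography and communication complexity, and one would like to know when one kind can be converted into another. In \emph{non-interactive simulation} (NIS), Alice sees $x\in\cX^N$ and Bob sees $y\in\cY^N$, where the pairs $(x_i,y_i)$ are independent draws from a \emph{source} $\mu$. Each player outputs an element of $[k]$, using private randomness but no communication. Their \emph{strategies} are therefore maps $A:\cX^N\to\Delta_k$ and $B:\cY^N\to\Delta_k$ into the probability simplex, and the outputs have joint law
\[
\nu_\mu(A,B)=\E_{(x,y)\sim\mu^{\otimes N}}[A(x)\otimes B(y)]\in\Delta_{k^2}.
\]
The problem originates with G\'acs and K\"orner \cite{GK73}, Wyner \cite{Wyn75} and Witsenhausen \cite{Wit75}. We follow the formulation of Kamath and Anantharam \cite{KA16}.

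\begin{definition}[Sample complexity]
Let $n_0(\mu,k,\eps)$ be the least $n$ with the following property. For every $N$ and all strategies $A,B$ on $N$ samples, there are strategies $\tilde A,\tilde B$ on $n$ samples with $\dTV(\nu_\mu(A,B),\nu_\mu(\tilde A,\tilde B))\le\eps$.
\end{definition}

\noindent{\bf Question.} How fast does $n_0(\mu,k,\eps)$ grow with $k$ and $1/\eps$?

\medskip
Computable bounds were found by Ghazi, Kamath \& Sudan \cite{GKS16} for $k=2$ and by De, Mossel \& Neeman \cite{DMN17,DMN18} for all $k$. Ghazi, Kamath \& Raghavendra \cite[Theorem 1.5]{GKR18} proved
\[
n_0\le\exp\Big(\mathrm{poly}\Big(k,\frac1\eps,\frac1{1-\rho},\log\frac1\alpha\Big)\Big),
\]
where $\rho$ is the maximal correlation of $\mu$ and $\alpha$ is its smallest nonzero atom. The best previous bound is Wang's $n_0\le C_\mu(k/\eps)^{A_\mu}$ \cite{Wan26}. Its exponent depends on the source, and the explicit exponent given there for $k=2$ always exceeds $8$.

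\subsection{NIS from Arbitrary Discrete Sources}

Our first result makes the exponent of $1/\eps$ universal and the dependence on $k$ polylogarithmic.

\begin{theorem}[NIS from Discrete Sources]\label{th:general}
There is an absolute constant $C$ such that the following holds. Let $\mu$ be a finite source with $q$ nonzero atoms, the smallest of which is $\alpha$. For all $k\ge2$ and $\eps\in(0,1)$,
\[
n_0(\mu,k,\eps)\le C\,\frac{q^2}{\alpha^3}\cdot\frac{\ln^2k}{\eps^2}.
\]
\end{theorem}

\paragraph{Remarks.}
\begin{enumerate}[(i)]
\item Since $q\le1/\alpha$, the dependence on the source is polynomial in $1/\alpha$. The case $\rho=1$ is included.
\item For $\rho<1$ the reduction is \emph{oblivious} in the sense of \cite{GKR18}: each new strategy depends only on the same player's old strategy and on a common random seed.
\item A factor $\log k$ is necessary for every non-product $\mu$ and small $\eps$. Consider the target $\mu^{\otimes t}$ with $t=\Theta(\log k)$. Outputs computed from $n$ samples have mutual information at most $n$ times that of $\mu$, and an error of $\eps$ changes mutual information by $O(\eps\log k+1)$.
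\end{enumerate}

\subsection{NIS from Transitive Sources}

Call $\mu$ \emph{transitive} if some finite group $G$ acts transitively on $\cX$ and on $\cY$, with $\mu(gx,gy)=\mu(x,y)$ for all $g,x,y$. Examples are the doubly symmetric binary sources, a uniform element of a finite group observed through additive noise, and random oblivious transfer.

\begin{theorem}[NIS from Transitive Sources]\label{th:transitive}
For every transitive source $\mu$ there is a constant $C_\mu$ such that $n_0(\mu,k,\eps)\le C_\mu k^5/\eps$ for all $k\ge2$ and $\eps\in(0,1)$.
\end{theorem}

Wang \cite{Wan26} gives a family of doubly symmetric binary sources with $n_0(\mu,2,\eps)=\Omega(1/\eps)$.\footnote{This lower bound is not in every arXiv version of \cite{Wan26}. We quote it without reproving it, and none of our proofs uses it.} Combined with Theorem~\ref{th:transitive}, this gives $n_0(\mu,2,\eps)=\Theta(1/\eps)$ for those sources.

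We have not been able to remove the transitivity hypothesis. For a source such as the uniform distribution on $\{(0,0),(0,1),(1,0)\}$, our best bound is Theorem~\ref{th:general}.

\subsection{Dimension Reduction over Gaussian Space}

Let $\cG_\rho$ be the law of two standard Gaussians with correlation $\rho\in(-1,1)$. Let $M$ be an $N\times D$ matrix of independent standard Gaussians. For a function $A$ on $\R^N$, the projection of \cite{GKR18} is
\[
A_M(a)=A\big(Ma/|a|_2\big),\qquad a\in\R^D.
\]
In \cite{GKR18} it is applied only after the strategies have been turned into low-degree multilinear polynomials. No such preparation is needed.

\begin{theorem}[Dimension Reduction over Gaussian Space]\label{th:gauss}
There is an absolute constant $C$ such that the following hold for all $N$ and all $\rho\in(-1,1)$.
\begin{enumerate}[(a)]
\item If $A,B:\R^N\to\Delta_k$ are measurable, $k\ge2$ and $D\ge4$, then
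\[
\E_M\ \dTV\big(\nu_{\cG_\rho}(A_M,B_M),\,\nu_{\cG_\rho}(A,B)\big)\le C\ln k/\sqrt D.
\]
\item If $A,B:\R^N\to\R$ are polynomials of degree at most $d$ with $\|A\|_2,\|B\|_2\le1$, where $d\ge1$ and $D\ge256d^2$, then
\[
\E_M\Big(\E_{\cG_\rho^{\otimes D}}[A_M(a)B_M(b)]-\E_{\cG_\rho^{\otimes N}}[A(x)B(y)]\Big)^2\le Cd^2/D.
\]
\end{enumerate}
\end{theorem}

Taking $A=B$ in (a), the part sizes and the noise stability of any partition into $k$ parts can be reproduced to within $\eps$ by a $\Delta_k$-valued function in dimension $O(\log^2k/\eps^2)$. By (b), dimension $O(d^2/\delta^3)$ gives error $\delta$ with probability $1-\delta$. The corresponding bound in \cite[Theorem 3.1]{GKR18} is $d^{O(d)}/\delta^4$, for multilinear polynomials only.

\subsection{Related Work and Comparisons}

The results of \cite{GKS16,DMN18,GKR18,Wan26} on finite sources all set aside some influential coordinates and replace the others by Gaussians. Our proofs of Theorems~\ref{th:general} and~\ref{th:transitive} never pass to Gaussian space. We do keep the plan of \cite{GKR18}, which is to make a random substitution and bound its mean and variance.

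For Gaussian sources, Wang \cite{Wan26} also projects simplex-valued functions, reaching dimension polynomial in $k/\eps$. Heilman \& Tarter \cite{HT22} show by a variational argument that $k^2$ Gaussian samples suffice with no error. As a bound on the number of samples, Theorem~\ref{th:gauss}(a) improves on theirs only when $\eps\gg(\log k)/k$, but it is oblivious.

Several tools are borrowed. Our random substitution is resampling with replacement, as in the bootstrap \cite{Efr79}. Comparisons between a type class and a product measure appear, for a different purpose, in \cite{BKLM21}. The conditioning in Appendix~\ref{apx:perturb} is the dependency-breaking device from parallel repetition \cite{Raz98,Hol07}. The rounding in Section~\ref{sec:transitive} is a nonlinear variant of the arguments of Beck \& Fiala \cite{BF81} and B\'ar\'any \& Grinberg \cite{BG81}.

\subsection{Outline of Proofs}

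\paragraph{Arbitrary sources.} Fix a random map $h:[N]\to[n]$ and feed sample $h(i)$ to coordinate $i$. Given the $n$ samples, the coordinates are independent draws from their empirical distribution. Two independent sets of samples, read through the same $h$, give inputs with maximal correlation $O(n^{-1/2})$. This quantity does not grow under tensor powers, so the output law concentrates over $h$, however large $N$ is.

The empirical distribution differs from $\mu$, which matters for functions such as majority. However, each player sees their own empirical marginal and can repair it privately. Once the marginals are exact, the output law is Lipschitz in the source, uniformly in $N$.

\paragraph{Transitive sources.} Both the repair and the fluctuation over $h$ cost $n^{-1/2}$. Transitivity lets us avoid the repair: we identify coordinates in pairs, twisting each identification by a group element, and a uniform twist has exact marginals. To avoid the fluctuation, we choose the twists so that their effects cancel. A constant fraction of the $N$ samples can then be removed at cost $O(1/N)$, and we iterate.

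\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects notation and two estimates. Section~\ref{sec:hash} analyzes the random identification. Sections~\ref{sec:general}, \ref{sec:transitive} and~\ref{sec:gauss} prove the three theorems, with two lemmas deferred to Appendices~\ref{apx:perturb} and~\ref{apx:matching}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Probability Spaces}

We write $|\cdot|_p$ for norms of finite-dimensional vectors and $\|\cdot\|_p$ for norms of functions. Thus $\dTV(\nu,\nu')=\frac12|\nu-\nu'|_1$. A finite source $\mu$ has support $\Omega\subseteq\cX\times\cY$ and marginals $\mu_A,\mu_B$, which we assume have full support.

The maximal correlation $\rho$ is the norm of the conditional expectation operator $L^2(\mu_B)\to L^2(\mu_A)$ on mean-zero functions. It is less than $1$ exactly when $\Omega$, viewed as a bipartite graph on $\cX\sqcup\cY$, is connected \cite{Wit75}.

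\subsection{Efron--Stein \& Hermite Analysis}

A function on a finite product space has an orthogonal Efron--Stein decomposition $f=\sum_Sf_S$. We put $f^{=j}=\sum_{|S|=j}f_S$. On Gaussian space, $f^{=j}$ denotes the part of Hermite degree $j$. In both cases let $W_j(f)=\|f^{=j}\|_2^2$ and $T_sf=\sum_js^jf^{=j}$. We use the following forms of hypercontractivity \cite[Chapters 9--11]{OD14}.
\begin{itemize}
\item On a power of a finite space whose atoms are all at least $\lambda$, we have $\|T_sf\|_2\le\|f\|_{p/(p-1)}$ whenever $p>2$ and $0\le s\le(p-1)^{-1/2}\lambda^{1/2-1/p}$.
\item On Gaussian space, $\|T_sf\|_2\le\|f\|_{1+s^2}$ for $0\le s\le1$. If $f$ has degree at most $d$, then $\|f\|_p\le(p-1)^{d/2}\|f\|_2$ for $p\ge2$.
\end{itemize}

\subsection{Useful Lemmas for Variance Bounds}

In this subsection, $\delta$ is a random variable in $[0,1]$ with $\E e^{\delta^2/s^2}\le2$.

\begin{lemma}\label{lem:levels}
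Let $0<r\le1$ and $s\le r/2$. Suppose $\sum_jR^jW_j(f)\le m^2e^{2R/r}$ for all $R\in(0,1]$. Then
\[
\E\sum_{j\ge2}\delta^jW_j(f)\le(5ms/r)^2.
\]
\end{lemma}
\begin{proof}
Take $R=\max(\delta,r)$ and $u=\delta/s$. Then
\[
\sum_{j\ge2}\delta^jW_j(f)\le(\delta/R)^2\sum_jR^jW_j(f)\le(\delta/r)^2m^2e^{2+2\delta/r}\le(ms/r)^2e^2\,u^2e^u.
\]
Since $u^2\le\frac2ee^{u^2/2}$ and $e^u\le e^{(1+u^2)/2}$, we have $\E u^2e^u\le4e^{-1/2}<25e^{-2}$.
\end{proof}

\begin{lemma}\label{lem:simplex}
Let $H$ be a $\Delta_K$-valued function, $K\ge4$, on a power of a finite space with atoms at least $\lambda$, or on Gaussian space with $\lambda=1$. Let $F$ be a random point of $\Delta_K$ with $\Var F_w\le\E\sum_{j\ge2}\delta^jW_j(H_w)$ for every $w\in[K]$. Then
\[
\E|F-\E F|_1\le10s\ln K/\lambda.
\]
\end{lemma}
\begin{proof}
Let $m_w=\max(\E H_w,1/K)$, so that $\sum_wm_w\le2$. We claim that for $R\in(0,1]$,
\[
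\sum_jR^jW_j(H_w)=\|T_{\sqrt R}H_w\|_2^2\le m_w^2K^{2R/\lambda}.
\]
If $2R\ge\lambda$, the left side is at most $\E H_w\le m_w^2K$. Otherwise apply hypercontractivity, with $p=\lambda/R$ in the finite case. As $0\le H_w\le1$, this gives the bound $m_w^{2-2R/\lambda}\le m_w^2K^{2R/\lambda}$.

Put $r=\lambda/\ln K$. If $s\le r/2$, Lemma~\ref{lem:levels} gives $\E|F_w-\E F_w|\le5m_ws/r$, and we sum over $w$. If $s>r/2$, the bound $|F-\E F|_1\le2$ suffices.
\end{proof}

\section{Dimension Reduction by Random Identification}\label{sec:hash}

The \emph{type} of a string $\omega\in\Omega^n$ is its empirical distribution. For $h:[N]\to[n]$, write $\omega\circ h=(\omega_{h(1)},\dots,\omega_{h(N)})$.

\begin{theorem}\label{th:hash}
Let $|\Omega|=q$, and let $\omega$ be uniform among the strings in $\Omega^n$ of a type $\tau$, where $\tau(c)\ge\lambda>0$ for all $c\in\Omega$. Let $H:\Omega^N\to\Delta_K$ with $K\ge4$, and put $F(h)=\E_\omega H(\omega\circ h)$. For uniformly random $h$,
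\[
\E_h\Big|F(h)-\E_{\tau^{\otimes N}}H\Big|_1\le\frac{10\,q\ln K}{\lambda^{3/2}\sqrt n}.
\]
\end{theorem}
\begin{proof}
For fixed $\omega$, the string $\omega\circ h$ has law $\tau^{\otimes N}$. So $\E_hF(h)=\E_{\tau^{\otimes N}}H$.

Let $\omega'$ be an independent copy of $\omega$, and let $\kappa$ be the type of $(\omega_j,\omega_j')_{j\le n}$. Both marginals of $\kappa$ equal $\tau$, and $\E\kappa=\tau\otimes\tau$. Let $P$ be the conditional expectation operator of $\kappa$ on $L^2(\tau)$, and let $\delta\le1$ be its norm on mean-zero functions.

Given $\omega$ and $\omega'$, the pair $(\omega\circ h,\omega'\circ h)$ has law $\kappa^{\otimes N}$. The operator $P^{\otimes N}$ preserves each Efron--Stein component. Hence, for each coordinate $f=H_w$,
\[
\E_hF_w(h)^2=\E_\kappa\sum_S\langle f_S,P^{\otimes N}f_S\rangle.
\]
The term $S=\emptyset$ is $(\E f)^2$. The terms with $|S|=1$ are linear in $\kappa$, so they have mean zero. Every other term is at most $\delta^{|S|}\|f_S\|_2^2$. Therefore
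\[
\Var F_w\le\E\sum_{j\ge2}\delta^jW_j(H_w).
\]

It remains to bound $\delta$. Put $Z_{cc'}=\kappa(c,c')-\tau(c)\tau(c')$. Comparing with the Hilbert--Schmidt norm,
\[
\delta^2\le\sum_{c,c'}\frac{Z_{cc'}^2}{\tau(c)\tau(c')}\le\frac1\lambda\sum_{c,c'}\frac{Z_{cc'}^2}{\tau(c)}.
\]
The count $n\kappa(c,c')$ is hypergeometric with $n\tau(c)$ draws. Hoeffding's bound for sampling without replacement \cite{Hoe63} gives $\E e^{tZ_{cc'}}\le e^{t^2\tau(c)/(8n)}$ for all real $t$. Averaging over a Gaussian $t$ yields $\E\exp(nZ_{cc'}^2/\tau(c))\le\sqrt2$. By convexity of the exponential, $\E\exp(n\lambda\delta^2/q^2)\le\sqrt2$. Now apply Lemma~\ref{lem:simplex} with $s=q/\sqrt{n\lambda}$.
\end{proof}

\section{Non-Interactive Simulation from Arbitrary Discrete Sources}\label{sec:general}

We need one further ingredient, proved in Appendix~\ref{apx:perturb}.

\begin{lemma}[Perturbing the source]\label{lem:perturb}
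Let $\Omega\subseteq\cX\times\cY$ be a connected bipartite graph on $\cX\sqcup\cY$ with $q$ edges. Let $\pi,\pi'$ be distributions on $\cX\times\cY$ with the same marginals, each giving mass at least $\lambda>0$ to every edge of $\Omega$. Then for all $N$ and all strategies $A,B$ with $k$ outputs,
\[
|\nu_\pi(A,B)-\nu_{\pi'}(A,B)|_1\le\frac{2q\ln k}{\lambda}\,|\pi-\pi'|_1.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:general}]
Suppose first that $\Omega$ is disconnected. Both players can tell whether a sample lies in a given component, an event of probability between $\alpha$ and $1-\alpha$. So $n$ samples give them a common random string whose atoms are at most $(1-\alpha)^n$. Assigning consecutive atoms to the $k^2$ outcomes approximates any target to within $k^2(1-\alpha)^n$. Hence
\begin{equation}\label{eq:disc}
n_0\le\lceil\alpha^{-1}\ln(k^2/\eps)\rceil,
\end{equation}
which is stronger than the claim. From now on $\Omega$ is connected.

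\begin{enumerate}
\item {\bf The new strategies.} For each distribution $\sigma$ on $\cX$, fix a channel that turns $\sigma$ into $\mu_A$ and changes its input with probability $\dTV(\sigma,\mu_A)$. A maximal coupling provides one. Let $A^\sigma$ be the strategy that passes each coordinate independently through this channel and then applies $A$. Define $B^\sigma$ likewise.

Let the $n$ samples be $\omega=(a_j,b_j)_{j\le n}$, with type $\tau$. Alice knows the marginal $\tau_A$ and Bob knows $\tau_B$. For $h:[N]\to[n]$ they use
\[
\tilde A_h(a)=A^{\tau_A}(a\circ h),\qquad\tilde B_h(b)=B^{\tau_B}(b\circ h).
\]

\item {\bf Good types.} Call $\tau$ \emph{good} if $|\tau-\mu|_1\le\alpha/3$. Since $\E|\tau-\mu|_1\le\sqrt{q/n}$, the type fails to be good with probability at most $3\alpha^{-1}\sqrt{q/n}$.

Let $\mu_\tau$ be the image of $\tau$ under the two channels. It has the same marginals as $\mu$. Also $|\mu_\tau-\tau|_1\le2|\tau-\mu|_1$, so $|\mu_\tau-\mu|_1\le3|\tau-\mu|_1$. If $\tau$ is good, both $\tau$ and $\mu_\tau$ are therefore at least $\alpha/2$ on $\Omega$.

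\item {\bf Concentration over $h$.} Condition on a good $\tau$, so that $\omega$ is uniform among the strings of that type. Let $F_\tau(h)$ be the conditional law of the outputs. The function $H=A^{\tau_A}\otimes B^{\tau_B}$ has mean $\nu_{\mu_\tau}(A,B)$ under $\tau^{\otimes N}$. Theorem~\ref{th:hash} gives
\[
\E_h|F_\tau(h)-\nu_{\mu_\tau}(A,B)|_1\le\frac{20\,q\ln k}{(\alpha/2)^{3/2}\sqrt n}.
\]

\item {\bf Returning to $\mu$.} For good $\tau$, Lemma~\ref{lem:perturb} gives
\[
|\nu_{\mu_\tau}(A,B)-\nu_\mu(A,B)|_1\le\frac{12\,q\ln k}{\alpha}\,|\tau-\mu|_1.
\]
\end{enumerate}

\paragraph{Putting it together.} Average over $\tau$, charging $2$ to the types that are not good. Using $q\le1/\alpha$,
\[
\E_h\big|\nu_\mu(\tilde A_h,\tilde B_h)-\nu_\mu(A,B)\big|_1=O\Big(\frac{q\ln k}{\alpha^{3/2}\sqrt n}\Big).
\]
Some fixed $h$ does at least as well as the average.
\end{proof}

\section{Non-Interactive Simulation from Transitive Sources}\label{sec:transitive}

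By \eqref{eq:disc} we may assume $\rho<1$. Put $K=k^2$. In this section and in Appendix~\ref{apx:matching}, $C$ denotes constants that depend only on $\mu$, and
\[
\bar\rho=\max(\rho,\tfrac12),\qquad\beta=\min\Big\{\frac1{12\sqrt q},\ \frac18\ln\frac1{\bar\rho}\Big\}.
\]

For $g\in G$, let $\kappa_g$ be the law of $(\omega,g\omega)$ with $\omega\sim\mu$. The players can produce two coordinates with this law from one sample, each applying $g$ to their own half. Let $\bar\kappa$ be the average of the $\kappa_g$. Let $\cP$ be the convex hull of $\mu^{\otimes2}$ and the $\kappa_g$.

Fix strategies $A,B$ on $N$ samples, and a \emph{matching} $\cM$, that is, a set of disjoint ordered pairs from $[N]$. For $p=(p_e)\in\cP^{\cM}$, let $F(p)\in\R^K$ be the output law when each pair $e$ has law $p_e$ and each unmatched coordinate has law $\mu$, all independently. The map $F$ is affine in each $p_e$.

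A \emph{mixed difference} in $e\ne e'$ is an expression
\[
F(p'_e,p'_{e'})-F(p'_e,p_{e'})-F(p_e,p'_{e'})+F(p_e,p_{e'}),
\]
with the remaining arguments fixed anywhere in $\cP$. The next lemma is proved in Appendix~\ref{apx:matching}.

\begin{lemma}[A good matching]\label{lem:matching}
If $N\ge3/\beta$, there is a matching $\cM$ with at least $\beta N/3$ pairs such that:
\begin{enumerate}[(a)]
\item $|F(\bar\kappa,\dots,\bar\kappa)-\nu_\mu(A,B)|_2\le C/N$.
\item Changing one argument of $F$ changes its value by at most $C/N$ in Euclidean norm.
\item All mixed differences in $e,e'$ have Euclidean norm at most $w_{ee'}=w_{e'e}$, where $\sum_{e'\ne e}w_{ee'}^2\le C/N^3$ for every $e$.
\end{enumerate}
\end{lemma}

We now round each $\bar\kappa$ to a single $\kappa_g$ while keeping $F$ almost constant.

\begin{lemma}[One round]\label{lem:round}
If $N\ge12K/\beta$, there are strategies $\tilde A,\tilde B$ on at most $(1-\beta/4)N$ samples with
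\[
|\nu_\mu(\tilde A,\tilde B)-\nu_\mu(A,B)|_2\le CK^2/N.
\]
\end{lemma}
\begin{proof}
Take $\cM$ from Lemma~\ref{lem:matching}. Write $p_e=\sum_gt_{e,g}\kappa_g$, where $t_e$ is a probability vector on $G$ that starts out uniform. Each pair will be \emph{waiting}, \emph{active} or \emph{fixed}. Initially all are waiting. Let $I$ denote the set of active pairs. While some pair is waiting, we perform the following two steps.
\begin{enumerate}
\item {\bf Activation.} Activate the waiting pair $e$ that minimizes $\sum_{e'\in I}w_{ee'}^2$.
\item {\bf Rounding.} This step is performed only if $|I|=K+1$. Consider all choices of probability vectors $(t'_e)_{e\in I}$ whose associated laws $p'_e$ satisfy
\begin{equation}\label{eq:linear}
\sum_{e\in I}\big[F(p'_e,p_{-e})-F(p)\big]=0.
\end{equation}
They form a polytope, which contains the current point. Move to one of its vertices. Declare fixed every active pair whose vector is now a point mass.
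\end{enumerate}
The polytope is defined by nonnegativity and $|I|+K$ linear equations. A vertex thus has at most $|I|+K$ nonzero entries, so at most $K$ pairs stay active. In particular, $|I|\le K$ before every activation.

Suppose $e$ is activated when $L$ pairs are waiting. By minimality and Lemma~\ref{lem:matching}(c), the sum of $w_{ee'}^2$ over the previously active pairs $e'$ is at most $CK/(LN^3)$. By Cauchy--Schwarz, the sum of the $w_{ee'}$ is at most $CKL^{-1/2}N^{-3/2}$.

Now consider a rounding step that follows this activation. Every active pair was activated when at least $L$ pairs were waiting. Charging each $w_{e'e''}$ to the later of its two pairs, we get
\[
\sum_{\{e',e''\}\subseteq I}w_{e'e''}\le CK^2L^{-1/2}N^{-3/2}.
\]
Telescoping twice shows that the change in $F$ equals the left side of \eqref{eq:linear} plus one mixed difference for each $\{e',e''\}\subseteq I$. So the step changes $F$ by at most $CK^2L^{-1/2}N^{-3/2}$. Each $L\le N$ occurs at most once, and the total change is at most $CK^2/N$.

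At the end, at most $K$ pairs are active. Reset them to $\mu^{\otimes2}$, which costs $CK/N$ by Lemma~\ref{lem:matching}(b). Each of the other pairs has some law $\kappa_g$ and saves one sample. There are at least $\beta N/3-K\ge\beta N/4$ of them. Adding the error from Lemma~\ref{lem:matching}(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:transitive}]
Let $n\ge12K/\beta$, and apply Lemma~\ref{lem:round} until at most $n$ samples remain. The sample counts at which it is applied all exceed $n$ and decrease geometrically. Their reciprocals therefore sum to at most $4/(\beta n)$, and the total Euclidean error is at most $CK^2/n$. Since $|v|_1\le k|v|_2$ on $\R^K$, the error in total variation is at most $Ck^5/n$.
\end{proof}

\section{Non-Interactive Simulation from Correlated Gaussian Sources}\label{sec:gauss}

\begin{proof}[Proof of Theorem~\ref{th:gauss}]
We treat both parts together, reading $\otimes$ as the ordinary product in part (b). For $t\in(-1,1)$ and independent standard Gaussian vectors $X,Z\in\R^N$, put
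\[
H_t(X,Z)=A(X)\otimes B\big(tX+\sqrt{1-t^2}\,Z\big),\qquad\nu(t)=\E H_t.
\]
Let $(a,b)\sim\cG_\rho^{\otimes D}$, and let $\hat\rho$ be the cosine of the angle between $a$ and $b$. Let $\Theta=(\theta_1,\theta_2)$ be a uniformly random $D\times2$ matrix with orthonormal columns. By rotation invariance, given $\hat\rho=t$, the normalized vectors are distributed as $\theta_1$ and $t\theta_1+\sqrt{1-t^2}\,\theta_2$. Hence
\[
\E_{a,b}[A_M(a)\otimes B_M(b)]=\E_{\hat\rho}F_{\hat\rho}(M),\qquad\text{where }F_t(M)=\E_\Theta H_t(M\Theta).
\]
For fixed $\Theta$, the matrix $M\Theta$ is standard Gaussian, so $\E_MF_t(M)=\nu(t)$. By the triangle inequality, it suffices to bound the fluctuation of $F_t$ uniformly in $t$, and the expected distance from $\nu(\hat\rho)$ to $\nu(\rho)$.

\paragraph{Variance bound.} Let $\Theta'$ be an independent copy of $\Theta$. Put $\Sigma=\Theta^{\top}\Theta'$, and let $\delta\le1$ be its operator norm. Given $\Theta$ and $\Theta'$, the matrices $M\Theta$ and $M\Theta'$ are jointly Gaussian with cross-covariance $I_N\otimes\Sigma$.

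Let $f$ be a coordinate of $H_t$. In $\E_M[f(M\Theta)f(M\Theta')]$, different Hermite degrees are orthogonal, and degree $j$ contributes at most $\delta^jW_j(f)$. The contribution of degree $1$ is linear in $\Sigma$, and $\E\Sigma=0$. So the corresponding coordinate of $F_t$ has variance at most $\E\sum_{j\ge2}\delta^jW_j(f)$.

Each entry of $\Sigma$ is distributed as a coordinate of a random unit vector, so its even moments are at most those of $\mathcal N(0,1/D)$. Thus $\E e^{D\Sigma_{ij}^2/4}\le\sqrt2$. By convexity, $\E e^{\delta^2/s^2}\le\sqrt2$ with $s=4/\sqrt D$.

In part (a), Lemma~\ref{lem:simplex} now gives $\E_M|F_t(M)-\nu(t)|_1\le80\ln k/\sqrt D$. In part (b), hypercontractivity and Cauchy--Schwarz give
\[
\sum_jR^jW_j(H_t)\le\|H_t\|_{1+R}^2\le\|A\|_{2+2R}^2\|B\|_{2+2R}^2\le(1+2R)^{2d}\le e^{4dR}.
\]
Lemma~\ref{lem:levels} applies with $m=1$ and $r=1/(2d)$, and yields $\Var_MF_t\le1600d^2/D$.

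\paragraph{Mean bound.} We first bound $\nu'$. In part (b), $\nu(t)=\sum_{j\le d}t^j\langle A^{=j},B^{=j}\rangle$, so $|\nu'(t)|\le d$.

In part (a), let $t=\sigma^2\in(0,1)$. The Hermite expansion gives
\[
t\,\nu'_{uv}(t)=\E\langle\nabla T_\sigma A_u,\nabla T_\sigma B_v\rangle,
\]
and Gaussian integration by parts gives
\[
\nabla T_\sigma A_u(x)=\frac{\sigma}{\sqrt{1-t}}\,\E_Z\big[A_u(\sigma x+\sqrt{1-t}\,Z)\,Z\big].
\]
Fix $x$, and let $\xi_u$ be a unit vector in the direction of this gradient. Since $A$ takes values in $\Delta_k$,
\[
\sum_u|\nabla T_\sigma A_u(x)|_2\le\frac\sigma{\sqrt{1-t}}\,\E\max_u\langle\xi_u,Z\rangle\le\sqrt{\frac{2t\ln k}{1-t}}.
\]
The same holds for $B$, so $|\nu'(t)|_1\le2\ln k/(1-t)\le4\ln k/(1-t^2)$. Replacing $B(y)$ by $B(-y)$ extends the last bound to negative $t$.

Thus $\nu$ is a Lipschitz function of Fisher's coordinate $\artanh t$, with constant $4\ln k$ in part (a) and $d$ in part (b). It remains to show that $\E|\artanh\hat\rho-\artanh\rho|=O(D^{-1/2})$.

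The component of $b$ along $a$ is $\rho|a|_2+\sqrt{1-\rho^2}\,g$, and the orthogonal component has length $\sqrt{1-\rho^2}\,\chi$. Here $g$ is standard Gaussian, $\chi^2$ is chi-squared with $D-1$ degrees of freedom, and $a,g,\chi$ are independent. Since $\sinh(\artanh t)=t/\sqrt{1-t^2}$,
\[
\sinh(\artanh\hat\rho)=\frac{|a|_2}{\chi}\sinh(\artanh\rho)+\frac g\chi.
\]
The function $\arsinh$ is $1$-Lipschitz, and $|\arsinh(cy)-\arsinh y|\le|\ln c|\le\frac12|c-1/c|$ for $c>0$. Therefore
\[
|\artanh\hat\rho-\artanh\rho|\le\frac{\big||a|_2^2-\chi^2\big|}{2|a|_2\,\chi}+\frac{|g|}{\chi}.
\]
We have $\E(|a|_2^2-\chi^2)^2=O(D)$, $\E|a|_2^{-2}=1/(D-2)$ and $\E\chi^{-2}=1/(D-3)$. By Cauchy--Schwarz, the right side has mean $O(D^{-1/2})$.
\end{proof}

\appendix

\section{Proof of the Perturbation Lemma}\label{apx:perturb}

\begin{proof}[Proof of Lemma~\ref{lem:perturb}]
We switch the coordinates from $\pi$ to $\pi'$ one at a time. At step $i$, the coordinates before $i$ have law $\pi'$ and those after $i$ have law $\pi$. Let $Z_i=(x_{<i},y_{>i})$. Because the marginals agree, $Z_i$ has the same law here as under $\pi^{\otimes N}$ or $\pi'^{\otimes N}$. Define the random functions
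\[
a_i(x)=\E[A(x_{<i},x,x_{>i})\mid Z_i],\qquad b_i(y)=\E[B(y_{<i},y,y_{>i})\mid Z_i].
\]
Only the conditional laws of $\pi$ enter into $a_i$, and only those of $\pi'$ enter into $b_i$.

Given $Z_i$, the strings $x_{>i}$ and $y_{<i}$ are independent. So step $i$ changes the output law by
\[
\E\sum_{x,y}(\pi'-\pi)(x,y)\;a_i(x)\otimes b_i(y).
\]
Both marginals of $\pi'-\pi$ vanish. We may therefore replace $a_i(x)$ by $a_i(x)-a_i(x_0)$ and $b_i(y)$ by $b_i(y)-b_i(y_0)$, for any fixed $x_0,y_0$. Writing $\osc(a)=\max_{x,x'}|a(x)-a(x')|_1$, we obtain
\begin{equation}\label{eq:hybrid}
|\nu_\pi(A,B)-\nu_{\pi'}(A,B)|_1\le|\pi-\pi'|_1\sum_i\E[\osc(a_i)\osc(b_i)].
\end{equation}

Now draw all $N$ coordinates from $\pi$, and let $U$ be Alice's output. Given $x_{\le i}$ and all of $y$, the law of $U$ is $a_i(x_i)$. Given $x_{<i}$ and all of $y$, it is $\bar a_i(y_i):=\sum_x\pi(x\mid y_i)a_i(x)$. The pair $(x_i,y_i)$ is independent of $Z_i$. Pinsker's inequality, with information measured in nats, gives
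\[
I(U;x_i\mid x_{<i},y_1,\dots,y_N)\ \ge\ \frac\lambda2\,\E\sum_{(x,y)\in\Omega}|a_i(x)-\bar a_i(y)|_1^2\ \ge\ \frac\lambda{2q}\,\E\osc(a_i)^2.
\]
For the last step, join any two letters of $\cX$ by a path in $\Omega$, and apply the triangle inequality and Cauchy--Schwarz.

By the chain rule, the left sides sum to at most $\ln k$. Hence $\sum_i\E\osc(a_i)^2\le2q\ln k/\lambda$. The same argument under $\pi'^{\otimes N}$, with the coordinates in reverse order, gives this bound for the $b_i$. Applying Cauchy--Schwarz to \eqref{eq:hybrid} finishes the proof.
\end{proof}

\section{Proof of the Matching Lemma}\label{apx:matching}

\begin{proof}[Proof of Lemma~\ref{lem:matching}]
Let $\cM_0$ consist of $m=\lfloor\beta N\rfloor$ uniformly random disjoint ordered pairs, labelled $1,\dots,m$. Define $F$ with respect to $\cM_0$. Passing to a sub-matching amounts to setting the other arguments to $\mu^{\otimes2}$. For a vector-valued function $f$, write $\|f\|_2^2=\E|f|_2^2$.

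\paragraph{Differences.} Let $H=A\otimes B$, viewed as a function on $(\Omega^N,\mu^{\otimes N})$. Then $\sum_S\|H_S\|_2^2\le1$.

For $p\in\cP$, let $1+\phi_p$ be the density of $p$ with respect to $\mu^{\otimes2}$. Each of the two coordinates has law $\mu$ under $p$, so $\phi_p$ has mean zero in each variable separately. Since $\mu(g\omega)=\mu(\omega)$, we have $\|\phi_{\kappa_g}\|_2^2=q-1$. By convexity, $\|\phi_p\|_2\le\sqrt q$ throughout $\cP$.

For $J\subseteq\cM_0$, let $S(J)$ be the set of coordinates that $J$ covers. Expanding the product of the densities,
\[
F(p)=\sum_{J\subseteq\cM_0}\E\Big[H_{S(J)}\prod_{e\in J}\phi_{p_e}\Big].
\]
The term indexed by $J$ has Euclidean norm at most $c_J:=q^{|J|/2}\|H_{S(J)}\|_2$. Changing $p_e$ therefore changes $F$ by at most $w_e:=2\sum_{J\ni e}c_J$. Likewise, mixed differences in $e,e'$ are at most $w_{ee'}:=4\sum_{J\ni e,e'}c_J$.

For a fixed set $J$ of $d$ labels, $S(J)$ is a uniformly random set of size $2d$. So
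\[
(\E c_J^2)^{1/2}\le q^{d/2}\binom N{2d}^{-1/2}\le\Big(\frac{2d\sqrt q}N\Big)^d.
\]
Let $j\in\{1,2\}$. By Minkowski's inequality, the sum of $c_J$ over all $J$ containing $j$ given labels has $L^2$ norm at most
\[
\sum_{d\ge j}\frac{m^{d-j}}{(d-j)!}\Big(\frac{2d\sqrt q}N\Big)^d\le\frac1{(\beta N)^j}\sum_{d\ge j}d^j(6\beta\sqrt q)^d\le\frac C{N^j}.
\]
Here we used $d^d/(d-j)!\le d^j3^d$ and $6\beta\sqrt q\le\frac12$. Thus
\begin{equation}\label{eq:w}
\E w_e^2\le C/N^2,\qquad\E\sum_{e'\ne e}w_{ee'}^2\le C/N^3.
\end{equation}

\paragraph{Bias.} This is where transitivity is used. It implies that $\mu_A$ and $\mu_B$ are uniform. Let $((x,y),(x',y'))\sim\bar\kappa$. Then $x'=gx$ is uniform and independent of $(x,y)$, and the same is true of $y'$. Since $g^{-1}$ is also uniform, each of $x$ and $y$ is independent of $(x',y')$.

Consequently, the conditional expectation operator of $\bar\kappa$ is a contraction $L^2(\mu_B^{\otimes2})\to L^2(\mu_A^{\otimes2})$. On functions of a single coordinate it agrees with the operator of $\mu^{\otimes2}$. The same is true of its adjoint, so it also preserves the Efron--Stein component indexed by both coordinates.

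Let $\cM\subseteq\cM_0$ be arbitrary, and give its pairs the law $\bar\kappa$. Compare the resulting operator on $N$ coordinates with that of $\mu^{\otimes N}$. Both preserve every Efron--Stein component $S$. Let $j(S)$ be the number of pairs of $\cM_0$ contained in $S$. On component $S$, the two operators agree if $j(S)=0$, and both always have norm at most $\bar\rho^{\,|S|-2j(S)}$.

Simultaneously for all $\cM\subseteq\cM_0$, the error in part (a) is therefore at most
\[
\gamma:=2\sum_{S:\,j(S)\ge1}\bar\rho^{\,|S|-2j(S)}\|A_S\|_2\|B_S\|_2.
\]
Fix $S$ of size $s$. Since $\bar\rho\ge\frac12$,
\[
\mathbf 1_{j(S)\ge1}\,\bar\rho^{-2j(S)}\le5^{j(S)}-1=\sum_{\emptyset\ne J\subseteq\cM_0}4^{|J|}\,\mathbf 1_{S(J)\subseteq S}.
\]
The event $S(J)\subseteq S$ has probability at most $(s/N)^{2|J|}$. As $s\le N$, the right side has mean at most
\[
\Big(1+\frac{4s^2}{N^2}\Big)^m-1\le\frac{4\beta s^2}N\exp(4\beta s)\le\frac{4\beta s^2}N\,\bar\rho^{-s/2}.
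\]
Now $s^2\bar\rho^{\,s/2}\le C$, and $\sum_S\|A_S\|_2\|B_S\|_2\le1$. Hence $\E\gamma\le C/N$.

\paragraph{Choosing the matching.} Put $Y_e=N^2w_e^2+N^3\sum_{e'\ne e}w_{ee'}^2$. By \eqref{eq:w} and the bound on $\E\gamma$, some $\cM_0$ satisfies
\[
N\gamma+\frac1m\sum_eY_e\le C.
\]
Let $\cM$ consist of its pairs with $Y_e\le2C$. There are at least $m/2\ge\beta N/3$ of them, and (a), (b) and (c) all hold.
\end{proof}

\end{document}
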